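\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Unit values of cyclotomic polynomials]{A Square-Root Bound for Unit Values of Cyclotomic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11R27; Secondary 11R06, 11R18, 11C08}
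\keywords{Exceptional units, cyclic resultants, cyclotomic points, Mahler measure}

\begin{document}

\begin{abstract}
Let $\alpha$ be a non-reciprocal algebraic integer of degree $d$. We prove that only $O(\sqrt d)$ cyclotomic polynomials take a unit value at $\alpha$. The order of this bound is optimal, so Silverman's problem on exceptional units among the powers of $\alpha$ is settled, up to a constant factor, in odd degree. For reciprocal $\alpha$ other than roots of unity, we bound the same count by $r/2+d^{1/2+o(1)}$, where $r$ is the number of conjugates on the unit circle. We also prove Stewart's conjecture that $\alpha-1,\dots,\alpha^d-1$ cannot all be units, for every odd $d\ge7$ and for every sufficiently large $d$.
\end{abstract}

\maketitle

\section{Introduction}

An \textit{exceptional unit} is an algebraic unit $u$ for which $u-1$ is also a unit. A number field contains finitely many of them, and fields with a large supply are of interest because of Lenstra's criterion for a field to be Euclidean~\cite{Len}. A natural place to look for such units is among the powers of a single number. Since $x^n-1$ is the product of the cyclotomic polynomials $\Phi_m(x)$ with $m\mid n$, this amounts to asking when $\Phi_m(\alpha)$ is a unit.

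Let $\alpha$ be a non-zero algebraic integer of degree $d$ that is not a root of unity, and put
\[
\cU(\alpha)=\{m\in\N:\ \Phi_m(\alpha)\text{ is a unit}\},\qquad U(\alpha)=\#\,\cU(\alpha).
\]
Let $E(\alpha)$ be the number of $n\in\N$ for which $\alpha^n-1$ is a unit, and let $E_0(\alpha)$ be the largest $n\ge0$ such that $\alpha^j-1$ is a unit for all $1\le j\le n$. Then
\[
E_0(\alpha)\le E(\alpha)\le U(\alpha).
\]
These quantities also arise for unimodular circulants and cyclically presented groups~\cite{Cre}, and in the study of integral torsion points~\cite{BIR,Yap}.

Using linear forms in logarithms, Stewart~\cite{St77} (see \cite[Section~1]{St12}) showed that
\begin{equation}\label{eq:stewart}
m\le e^{452}d^{67}\qquad\text{for every } m\in\cU(\alpha).
\end{equation}
Silverman~\cite{Sil} took up the problem of how large $E(\alpha)$ and $U(\alpha)$ can be in terms of $d$. He proved that $U(\alpha)=O(d^{1+0.7/\log\log d})$, and described examples of Boyd in which the count has order at least $d^{0.6/\log\log d}$.

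Much larger examples were found by Mossinghoff, Pinner and Vaaler~\cite{MPV}. By perturbing products of cyclotomic polynomials, they obtained $U(\alpha)\ge(\pi/\sqrt3+o(1))\sqrt d$ for a sequence of degrees.

Later, Stewart~\cite{St12,St13} proved, among other estimates, that $E_0(\alpha)=O\bigl(d(\log d)^4/(\log\log d)^3\bigr)$. He also found that $E_0(\alpha)=d$ occurs for each $d\le6$ but not for $d=7$, and conjectured that $E_0(\alpha)<d$ whenever $d\ge7$.

These results place the exponent of $d$ between $1/2$ and $1$. To our knowledge, no upper bound with an exponent below $1$ has appeared, even when $\alpha$ is \textit{non-reciprocal}, that is, not conjugate to $1/\alpha$. Every $\alpha$ of odd degree is non-reciprocal. Define
\[
u(d)=\max_{\deg\alpha=d}U(\alpha),\qquad e(d)=\max_{\deg\alpha=d}E_0(\alpha),
\]
and let $A=\zeta(2)\zeta(3)/\zeta(6)=1.9435\ldots$. Our first result determines the order of both functions in odd degree.

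\begin{thm}\label{thm:main}
If $\alpha$ is non-reciprocal of degree $d$, then
\begin{equation}\label{eq:main}
\sum_{m\in\cU(\alpha)}\varphi(m)\le22d,
\end{equation}
and hence $U(\alpha)=O(\sqrt d)$. As $d\to\infty$ through the odd integers,
\begin{align}
\sqrt{2A}+o(1)\ \le\ &\frac{u(d)}{\sqrt d}\ \le\ \sqrt{44A}+o(1),\label{eq:u}\\
\frac{\pi}{\sqrt3}+o(1)\ \le\ &\frac{e(d)}{\sqrt d}\ \le\ \frac{2\pi}{\sqrt3}+o(1).\label{eq:e}
\end{align}
\end{thm}

Proposition~\ref{prop:dichotomy} gives more than \eqref{eq:main}: outside a set of indices satisfying the same bound, the norm of $\Phi_m(\alpha)$ is exponentially large in $\varphi(m)$.

For reciprocal numbers, the exponent $1/2$ persists unless many conjugates lie on the unit circle. Write $M(\alpha)$ for the Mahler measure of $\alpha$.

\begin{thm}\label{thm:general}
There are effectively computable absolute constants $C_1,C_2$ such that, if $\alpha$ has degree $d\ge2$ and exactly $r$ conjugates of modulus $1$, then
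\[
U(\alpha)\ \le\ \frac r2+C_1\sqrt d\left(1+\frac{\log d}{\log M(\alpha)}\right)\ \le\ \frac r2+C_2\sqrt d\,(\log d)^4.
\]
\end{thm}

The case $r=0$ has a dynamical interpretation.

\begin{coro}\label{coro:torus}
Every hyperbolic automorphism of $\R^d/\Z^d$ has a non-zero periodic point of period $O(\sqrt d(\log d)^4)$, and of period $O(\sqrt d)$ if $d$ is odd. Neither bound can be replaced by $o(\sqrt d)$.
\end{coro}

Our last theorem concerns Stewart's conjecture.

\begin{thm}\label{thm:stewart}
We have $e(d)<d$ for every odd $d\ge7$, and for every even $d$ larger than an effectively computable constant.
\end{thm}

Two cases are left open. We do not determine the order of $u(d)$ or $e(d)$ for even $d$, because Theorem~\ref{thm:general} gives only $(\frac12+o(1))d$ when almost all conjugates have modulus $1$, as for Salem numbers. Proposition~\ref{prop:finite} shows that a square-root bound can fail for at most finitely many numbers of each degree. Stewart's conjecture also remains unproved for finitely many even degrees.

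\subsection{Outline of the proofs}

Let $f$ be the minimal polynomial of $\alpha$ and let $g(x)=f(x)/f(1/x)$. If $f$ takes a unit value at a root of unity $\xi$, then $g(\xi)$ is a root of unity. In Section~\ref{sec:points}, we use this to place all the unit values, for all $m$ at once, on a single curve of bidegree $(d,1)$. When $\alpha$ is non-reciprocal, a theorem of Beukers and Smyth bounds the number of cyclotomic points on this curve independently of the coefficients of $f$ (Proposition~\ref{prop:dichotomy}).

Section~\ref{sec:consecutive} treats $E_0(\alpha)$. Here the cyclotomic points satisfy the single equation $g(\xi^2)=g(\xi)^2$, which leads to a better constant (Proposition~\ref{prop:consecutive}). Section~\ref{sec:mainproof} supplies examples in every large degree and completes the proof of Theorem~\ref{thm:main}.

For reciprocal $\alpha$, the function $g$ is a monomial and carries no information. In Section~\ref{sec:reciprocal}, we instead sum $\log|f(\xi)|$ over all the relevant roots of unity and estimate the sum by means of two discriminants (Lemma~\ref{lem:energy} and Proposition~\ref{prop:average}). This proves Theorem~\ref{thm:general}. Section~\ref{sec:stewart} deals with degrees $7$ and $9$ and deduces Theorem~\ref{thm:stewart}.

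\subsection{Notation}

Unless stated otherwise, $\alpha$ is a non-zero algebraic integer of degree $d$ that is not a root of unity, $f\in\Z[x]$ is its minimal polynomial, and
\[
f^*(x)=x^df(1/x),\qquad g(x)=\frac{f(x)}{f(1/x)}.
\]
At every root of unity, $g$ is defined and has modulus $1$. The number $\alpha$ is non-reciprocal exactly when $f$ and $f^*$ are coprime. If $\alpha$ is reciprocal, then inversion permutes its conjugates without fixed points, so $d$ is even. If some conjugate has modulus $1$, then its inverse is its complex conjugate, so $\alpha$ is reciprocal.

For a monic polynomial $P$, the Mahler measure $M(P)$ is the product of $\max(1,|a|)$ over the roots $a$ of $P$. We put $M(\alpha)=M(f)$, which exceeds $1$ by Kronecker's theorem. The absolute logarithmic Weil height is denoted by $h$, and $\zeta_m=\exp(2\pi i/m)$. Since
\begin{equation}\label{eq:res}
\bigl|N_{\Q(\alpha)/\Q}\,\Phi_m(\alpha)\bigr|=|\Res(f,\Phi_m)|=\bigl|N_{\Q(\zeta_m)/\Q}\,f(\zeta_m)\bigr|,
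\end{equation}
we have $m\in\cU(\alpha)$ if and only if $f(\zeta_m)$ is a unit. All implied constants are absolute.

\subsection{Estimates involving Euler's function}

We need the classical formula
\begin{equation}\label{eq:mertens}
\sum_{m\le n}\varphi(m)=\left(\frac3{\pi^2}+o(1)\right)n^2,
\end{equation}
and the fact that $\#\{m:\varphi(m)\le y\}\sim Ay$, for which see~\cite{Bat}. List the positive integers as $m_1,m_2,\dots$ in such a way that $\varphi(m_k)$ is non-decreasing. Then $\varphi(m_k)\sim k/A$, and summation gives
\begin{equation}\label{eq:minphi}
\min_{\substack{S\subset\N\\ \#S=k}}\ \sum_{m\in S}\varphi(m)=\left(\frac1{2A}+o(1)\right)k^2 .
\end{equation}
In particular, every finite set $S\subset\N$ satisfies
\begin{equation}\label{eq:count}
\#S=O\Bigl(\Bigl(\sum_{m\in S}\varphi(m)\Bigr)^{1/2}\Bigr),
\end{equation}
with an effective constant.

\section{Non-reciprocal numbers and cyclotomic points}\label{sec:points}

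\subsection{Two theorems on roots of unity}

A \textit{cyclotomic point} of a Laurent polynomial $H(x,y)$ is a zero of $H$ whose coordinates are both roots of unity.

\begin{thm}[Beukers and Smyth~{\cite[Section~4]{BS}}]\label{thm:BS}
Suppose that the Newton polygon of $H\in\C[x^{\pm1},y^{\pm1}]$ has area $V>0$, and that $H$ is not divisible by any binomial $x^iy^j-\xi$, where $(i,j)\ne(0,0)$ and $\xi$ is a root of unity. Then $H$ has at most $22V$ cyclotomic points.
\end{thm}

\begin{thm}[Amoroso and Dvornicich~\cite{AD}]\label{thm:AD}
If $\gamma$ is a non-zero element of a cyclotomic field and is not a root of unity, then $h(\gamma)\ge(\log5)/12$.
\end{thm}

\subsection{The curve attached to \texorpdfstring{$\alpha$}{alpha}}

Let $\cT(\alpha)$ be the set of $m\in\N$ for which $g(\zeta_m)$ is a root of unity.

\begin{prop}\label{prop:dichotomy}
If $\alpha$ is non-reciprocal, then
\[
\sum_{m\in\cT(\alpha)}\varphi(m)\le22d,
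\]
and $\bigl|N_{\Q(\alpha)/\Q}\,\Phi_m(\alpha)\bigr|\ge5^{\varphi(m)/12}$ for every $m\notin\cT(\alpha)$. In particular, $\cU(\alpha)\subseteq\cT(\alpha)$.
\end{prop}

\begin{proof}
Consider
\[
H(x,y)=yf^*(x)-f(x).
\]
As $f$ is monic and $f(0)\ne0$, the monomials $1$, $x^d$, $y$ and $x^dy$ all occur in $H$. Its Newton polygon is therefore a rectangle of area $d$.

The polynomial $H$ has degree one in $y$, and its two coefficients are coprime because $\alpha$ is non-reciprocal. Thus $H$ is irreducible in $\C[x,y]$, and hence in $\C[x^{\pm1},y^{\pm1}]$. If a binomial divided $H$, then $H$ would be a monomial times that binomial. This is impossible, since $H$ has at least four terms. By Theorem~\ref{thm:BS}, $H$ has at most $22d$ cyclotomic points.

Let $m\in\cT(\alpha)$. By Galois conjugation, $g(\xi)$ is a root of unity for each primitive $m$-th root of unity $\xi$, and so $(\xi,\xi^{-d}g(\xi))$ is a cyclotomic point of $H$. As $m$ and $\xi$ vary, these points have distinct first coordinates. This proves the first inequality.

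Now let $m\notin\cT(\alpha)$, and put $\gamma=g(\zeta_m)=f(\zeta_m)/f(\zeta_m^{-1})$. Every conjugate of $\gamma$ has modulus $1$. Hence only the finite places contribute to its height, and $\varphi(m)h(\gamma)$ is the logarithm of the norm of the denominator ideal of $\gamma$ in $\Z[\zeta_m]$. That ideal divides $f(\zeta_m^{-1})$. By \eqref{eq:res} and Theorem~\ref{thm:AD},
\[
\log\bigl|N_{\Q(\alpha)/\Q}\,\Phi_m(\alpha)\bigr|\ \ge\ \varphi(m)h(\gamma)\ \ge\ \frac{\log5}{12}\,\varphi(m).\qedhere
\]
\end{proof}

\begin{rem}
The inclusion $\cU(\alpha)\subseteq\cT(\alpha)$ needs only the classical consequence of Kronecker's theorem that a unit of a cyclotomic field, divided by its complex conjugate, is a root of unity. For earlier work on polynomials with unit values at roots of unity, see Kaminski~\cite{Kam} and Cremona~\cite{Cre}. The idea of applying Theorem~\ref{thm:AD} to $f(\xi)/f(\xi^{-1})$ is due to Amoroso and Dvornicich~\cite{AD}, who used it to bound the Mahler measure of a non-reciprocal number from below. Theorem~\ref{thm:BS} is also applied to a curve of degree one in $y$ by Roy and Yatsyna~\cite[Section~3]{RY}, in order to control cyclotomic factors in a construction of Salem numbers.
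\end{rem}

\section{Consecutive powers and integral group rings}\label{sec:consecutive}

When $\alpha^m-1$ is a unit, the values of $g$ at the different $m$-th roots of unity are linked to one another. This follows from a standard argument on units of group rings, which goes back to Higman~\cite{Hig}. Put $R_m=\Z[x]/(x^m-1)$.

\begin{lem}\label{lem:groupring}
Let $m\in\N$.
\begin{enumerate}
\item[(a)] If $w\in R_m$ satisfies $|w(\xi)|=1$ whenever $\xi^m=1$, then $w=\pm x^b$ for some integer $b$.
\item[(b)] If $\alpha^m-1$ is a unit, then there is an integer $b$ such that $g(\xi)=\xi^b$ whenever $\xi^m=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $w=\sum_{j=0}^{m-1}w_jx^j$. Parseval's identity gives $\sum_jw_j^2=1$, and (a) follows because the $w_j$ are integers.

In (b), multiplication by $f$ on $R_m$ has determinant $\pm\Res(f,x^m-1)=\pm1$. So $f(x)$ is invertible in $R_m$, as is its image $f(x^{-1})$ under the automorphism $x\mapsto x^{-1}$. Part (a) applies to $w=f(x)f(x^{-1})^{-1}$, and the sign is $+$ since $w(1)=1$.
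\end{proof}

\begin{prop}\label{prop:consecutive}
If $\alpha$ is non-reciprocal and $E_0(\alpha)\ge n\ge3$, then
\[
\sum_{m\le n}\varphi(m)\le4d-4.
\]
\end{prop}

\begin{proof}
Put $G(x)=g(x^2)/g(x)^2$ and
\[
W(x)=f(x^2)f(x^{-1})^2-f(x^{-2})f(x)^2=f(x^{-2})f(x)^2\bigl(G(x)-1\bigr).
\]
Since $f$ and $f^*$ are coprime, $g(x)^2$ has exactly $d$ distinct zeros in $\C^*$, while $g(x^2)$ has $2d$. Therefore $W\ne0$. The exponents of the Laurent polynomial $W$ lie in $[-2d,2d]$, so $W$ has at most $4d$ zeros in $\C^*$, counted with multiplicity.

By Lemma~\ref{lem:groupring}(b), we have $G(\xi)=1$, and hence $W(\xi)=0$, for every root of unity $\xi$ of order at most $n$. There are $\sum_{m\le n}\varphi(m)$ such points.

Three of them are multiple zeros. Let $\lambda(x)=xg'(x)/g(x)$. From $g(1/x)=1/g(x)$ we obtain $\lambda(1/x)=\lambda(x)$, and
\[
\frac{xG'(x)}{G(x)}=2\lambda(x^2)-2\lambda(x).
\]
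The right-hand side vanishes at $x=\zeta_3^{\pm1}$, where $x^2=1/x$. So $G-1$ has a zero of order at least $2$ at each of these two points. Moreover, $\lambda(e^t)$ is an even function of $t$, so the right-hand side is $O(t^2)$ at $x=e^t$ as $t\to0$. So $G-1$ has a zero of order at least $3$ at $x=1$. Altogether, $\sum_{m\le n}\varphi(m)+4\le4d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainproof}

\subsection{Examples of prescribed degree}

The lower bounds come from perturbing a product of cyclotomic polynomials, as in~\cite{MPV}. We include a parameter in order to obtain non-reciprocal numbers of an exact degree.

\begin{prop}\label{prop:examples}
Let $S\subset\N$ be a non-empty set with $\sum_{m\in S}\varphi(m)\le d-3$. Then there are infinitely many non-reciprocal units $\alpha$ of degree $d$ with $S\subseteq\cU(\alpha)$.
\end{prop}

\begin{proof}
Let $F=\prod_{m\in S}\Phi_m$ and $k=d-1-\deg F\ge2$, and put
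\[
f_t(x)=x^k(x-t)F(x)-1.
\]
This polynomial has degree one in $t$, with the coprime coefficients $-x^kF$ and $x^{k+1}F-1$. It is therefore irreducible in $\Q[t,x]$. By Hilbert's irreducibility theorem, $f_t$ is irreducible over $\Q$ for infinitely many $t\in\Z$.

Take such a $t$ with $|t|$ so large that the coefficient of $x^{d-1}$ in $f_t$ exceeds $d$ in absolute value, and let $\alpha$ be a root of $f_t$. Then $\alpha$ is not a root of unity. The coefficient of $x$ in $f_t$ is zero, so $f_t^*$ is not a constant multiple of $f_t$, and $\alpha$ is non-reciprocal. Finally, the relation $\alpha^k(\alpha-t)F(\alpha)=1$ shows that $\alpha$ and all the numbers $\Phi_m(\alpha)$ with $m\in S$ are units. It also determines $t$ from $\alpha$, so we obtain infinitely many $\alpha$.
\end{proof}

\subsection{Bounds on \texorpdfstring{$u(d)$ and $e(d)$}{u(d) and e(d)}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
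Proposition~\ref{prop:dichotomy} gives \eqref{eq:main}, and then $U(\alpha)=O(\sqrt d)$ by \eqref{eq:count}.

Let $d$ be odd, so that every $\alpha$ of degree $d$ is non-reciprocal. The upper bound in \eqref{eq:u} follows from \eqref{eq:main} and \eqref{eq:minphi}. The upper bound in \eqref{eq:e} follows from Proposition~\ref{prop:consecutive} and \eqref{eq:mertens}.

For the lower bounds we apply Proposition~\ref{prop:examples} twice. By \eqref{eq:minphi}, its hypothesis holds for a set $S$ with $(\sqrt{2A}+o(1))\sqrt d$ elements, which gives \eqref{eq:u}. By \eqref{eq:mertens}, it holds for $S=\{1,\dots,n\}$ with $n=(\pi/\sqrt3+o(1))\sqrt d$. In that case $E_0(\alpha)\ge n$, which gives \eqref{eq:e}.
\end{proof}

\begin{rem}
For non-reciprocal $\alpha$, inequality \eqref{eq:main} shows that $\varphi(m)\le22d$ for every $m\in\cU(\alpha)$. Hence \eqref{eq:stewart} improves to $m=O(d\log\log d)$ for $d\ge3$. Proposition~\ref{prop:examples}, with $S=\{m\}$ and $m$ a product of the first few primes, shows that this order cannot be lowered.
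\end{rem}

\section{Reciprocal numbers}\label{sec:reciprocal}

\subsection{A discriminant inequality}

Let $P\in\Z[x]$ be monic, with distinct non-zero roots $a_1,\dots,a_N$. Reflect the roots into the closed unit disc by setting
\[
b_i=\begin{cases}a_i&\text{if }|a_i|\le1,\\ 1/\overline{a_i}&\text{if }|a_i|>1.\end{cases}
\]
Let $\cJ$ be the set of ordered pairs $(i,j)$ with $i\ne j$ and $b_i=b_j$. For such a pair, $a_i$ and $a_j$ are mirror images in the unit circle, and $|b_i|<1$. In particular, $\#\cJ\le N$. Given a real number $K\ge2$, put $\rho=1-1/K$ and define the non-negative quantities
\[
\cE(P)=\sum_{k\ge1}\frac{\rho^k}{k}\Bigl|\sum_{i=1}^Nb_i^k\Bigr|^2,\qquad
\cG(P)=\sum_{(i,j)\in\cJ}\log\frac1{1-|b_i|^2}.
\]

The next lemma extends the smoothed discriminant estimate of Roy and Yatsyna~\cite[Lemma~6.6]{RY} to points off the unit circle. The term $\cG(P)$ measures how closely mirror pairs approach the circle. Root separation is used for the same purpose by Dimitrov and Habegger~\cite{DH}, following Mahler and Mignotte.

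\begin{lem}\label{lem:energy}
With the notation above,
\[
\cE(P)+\cG(P)\le2N\log M(P)+2N\log K+\frac{2N^2}{K}.
\]
\end{lem}

\begin{proof}
Expanding the logarithm as a power series gives
\begin{equation}\label{eq:expand}
\cE(P)=-\sum_{i,j=1}^N\log\bigl|1-\rho\,b_i\overline{b_j}\bigr|.
\end{equation}
Next, for all $i$ and $j$,
\[
\frac{|a_i-a_j|}{\max(1,|a_i|)\max(1,|a_j|)}\le\bigl|1-b_i\overline{b_j}\bigr|.
\]
Indeed, equality holds if exactly one of $a_i,a_j$ lies outside the closed unit disc. Otherwise the left-hand side equals $|b_i-b_j|$, and
\[
\bigl|1-b_i\overline{b_j}\bigr|^2-|b_i-b_j|^2=(1-|b_i|^2)(1-|b_j|^2)\ge0.
\]
Write $\sum'$ for a sum over the ordered pairs with $b_i\ne b_j$. Since $\disc P$ is a non-zero integer, we obtain
\begin{equation}\label{eq:disc}
0\le\log|\disc P|\le2N\log M(P)-\cG(P)+{\sum}'\log\bigl|1-b_i\overline{b_j}\bigr|.
\end{equation}

For $|z|\le1$ we have
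\[
|1-\rho z|^2-\rho^2|1-z|^2=(1-\rho)(1+\rho-2\rho\re z)\ge0,
\]
and $\log(1/\rho)\le2/K$. Hence
\[
{\sum}'\log\bigl|1-b_i\overline{b_j}\bigr|\le{\sum}'\log\bigl|1-\rho\,b_i\overline{b_j}\bigr|+\frac{2N^2}K.
\]
At most $2N$ pairs are omitted from $\sum'$, and each contributes at most $\log K$ to the right-hand side of \eqref{eq:expand}. The last sum is therefore at most $-\cE(P)+2N\log K$. Substituting into \eqref{eq:disc} proves the lemma.
\end{proof}

\subsection{Averaging over the unit values}

Let $X\ge2$. The arguments of two distinct roots of unity of order at most $X$ differ by at least $2\pi/X^2$ modulo $2\pi$, so their distance is at least $4/X^2$. We say that a root of unity $\xi$ of order at most $X$ is \textit{close} to $z\in\C$ if $|z-\xi|<2/X^2$. At most one such $\xi$ is close to any given $z$.

\begin{prop}\label{prop:average}
Let $\alpha$ be reciprocal, let $X\ge d$, and let $S\subseteq\cU(\alpha)\cap[1,X]$. Suppose that no root of unity whose order lies in $S$ is close to a conjugate of $\alpha$ of modulus $1$. Then
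\[
\sum_{m\in S}\varphi(m)\le150\,d\left(1+\frac{\log X}{\log M(\alpha)}\right)^2.
\]
\end{prop}

\begin{proof}
We may assume that $S$ is non-empty. Put $\mu=\log M(\alpha)$ and $F=\prod_{m\in S}\Phi_m$. Let $Z$ be the set of roots of $F$, and let $D=\#Z=\sum_{m\in S}\varphi(m)$. Then $D\le X^2$ and $2\le d\le X$. Apply Lemma~\ref{lem:energy} to $f$ and to $F$ with $K=X^4$. As $2<3\log X$, we find that
\begin{equation}\label{eq:budgets}
\cE(f)+\cG(f)\le11d(\mu+\log X),\qquad\cE(F)\le11D\log X.
\end{equation}

Let $b_1,\dots,b_d$ be the reflected roots of $f$. For $|\xi|=1$ we have $|f(\xi)|=M(\alpha)\prod_i|1-b_i\overline\xi|$. Since $S\subseteq\cU(\alpha)$, the product of $|f(\xi)|$ over $\xi\in Z$ equals $1$. Thus
\[
D\mu=-\sum_{i=1}^d\sum_{\xi\in Z}\log\bigl|1-b_i\overline\xi\bigr|.
\]
Using $|1-\rho z|\le|1-z|+1/K$ for $|z|\le1$, we obtain $D\mu\le\Sigma_1+\Sigma_2$, where
\[
\Sigma_1=-\sum_{i,\xi}\log\bigl|1-\rho\,b_i\overline\xi\bigr|,\qquad
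\Sigma_2=\sum_{i,\xi}\log\left(1+\frac1{K|b_i-\xi|}\right).
\]

The Cauchy--Schwarz inequality and \eqref{eq:budgets} give
\begin{align*}
\Sigma_1&=\re\sum_{k\ge1}\frac{\rho^k}k\Bigl(\sum_ib_i^k\Bigr)\Bigl(\sum_{\xi\in Z}\overline\xi^{\,k}\Bigr)\\
&\le\sqrt{\cE(f)\cE(F)}\le11\sqrt{dD}\,(\mu+\log X).
\end{align*}

In $\Sigma_2$, each pair for which $\xi$ is not close to $b_i$ contributes at most $1/(2X^2)$. These pairs contribute at most $d/2$ in total. Suppose now that $\xi$ is close to $b_i$. By hypothesis, $|b_i|<1$. Also $|b_i-\xi|+1/K<1$, so this pair contributes at most
\[
\log\frac1{|b_i-\xi|}\le\log\frac1{1-|b_i|}\le\log\frac2{1-|b_i|^2}.
\]
Because $\alpha$ is reciprocal, the roots of $f$ are invariant under $a\mapsto1/\overline a$, and so $(i,j)\in\cJ$ for some $j$. Each $i$ occurs in at most one close pair. Therefore
\[
\Sigma_2\le\frac d2+d\log2+\cG(f)\le14d(\mu+\log X).
\]

Finally, put $s=1+(\log X)/\mu\ge1$. Combining the two estimates and dividing by $\mu$, we get
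\[
D\le11s\sqrt{dD}+14ds\le\frac D2+61ds^2+14ds^2,
\]
that is, $D\le150ds^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For non-reciprocal $\alpha$, the first inequality follows from Theorem~\ref{thm:main}. Let $\alpha$ be reciprocal and take $X=e^{452}d^{67}$, so that $\cU(\alpha)\subseteq[1,X]$ by \eqref{eq:stewart}.

Form $S$ by deleting from $\cU(\alpha)$ the order of every root of unity that is close to a conjugate of modulus $1$. These conjugates are non-real, so they form $r/2$ complex conjugate pairs, and each pair causes at most one deletion. By Proposition~\ref{prop:average} and \eqref{eq:count},
\[
U(\alpha)\le\frac r2+\#S\le\frac r2+O\left(\sqrt d\left(1+\frac{\log d}{\log M(\alpha)}\right)\right).
\]

Dobrowolski's theorem~\cite{Dob} implies that $\log M(\alpha)\ge c(\log d)^{-3}$ for $d\ge2$, with an effective absolute constant $c>0$. This gives the second inequality.
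\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:torus}]
Let $B\in\mathrm{GL}_d(\Z)$ have no eigenvalue of modulus $1$. Then $B^n$ has $|\det(B^n-I)|$ fixed points on $\R^d/\Z^d$. If there is no non-zero periodic point of period at most $N$, then $E_0(\alpha)\ge N$ for every eigenvalue $\alpha$ of $B$. Each eigenvalue has degree between $2$ and $d$, and has $r=0$. So Theorem~\ref{thm:general} gives $N=O(\sqrt d(\log d)^4)$. If $d$ is odd, then some eigenvalue has odd degree, and Theorem~\ref{thm:main} gives $N=O(\sqrt d)$.

For the last assertion, take the companion matrix of a unit given by Proposition~\ref{prop:examples} with $S=\{1,\dots,n\}$ and $n=(\pi/\sqrt3+o(1))\sqrt d$. It is hyperbolic because the unit is non-reciprocal, and it has no non-zero periodic point of period at most $n$.
\end{proof}

\subsection{Conjugates on the unit circle}

The term $r/2$ arises because we cannot exclude that many conjugates lie extremely near roots of unity. Cheng~\cite{Cheng} studies a related difficulty for cyclic resultants under the uniform $abc$ conjecture. We record an unconditional but ineffective statement, which is a direct consequence of a theorem of Ru and Wong.

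\begin{prop}\label{prop:finite}
For each $d$, all but finitely many $\alpha$ of degree $d$ satisfy $\sum_{m\in\cU(\alpha)}\varphi(m)\le2d$.
\end{prop}

\begin{proof}
By \eqref{eq:stewart}, only finitely many sets occur as $\cU(\alpha)$ in degree $d$. Fix one of them, say $S$, with $\sum_{m\in S}\varphi(m)>2d$. Choose distinct roots of unity $\xi_0,\dots,\xi_{2d}$ whose orders lie in $S$, and let $k$ be the number field that they generate.

View $P\mapsto P(\xi_j)$ as a linear form $\ell_j$ in the $d+1$ coefficients of a polynomial $P$ of degree at most $d$. Any $d+1$ of these forms are independent, by the Vandermonde determinant. For $2d+1$ forms with this property, Ru and Wong~\cite{RW} proved that only finitely many points of $\mathbb P^d(k)$ make all the ratios $\ell_j/\ell_0$ units of the ring of integers of $k$. If $\cU(\alpha)=S$, then the coefficients of $f$ give such a point. Since $f$ is monic, the point determines $f$.
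\end{proof}

\section{Stewart's conjecture}\label{sec:stewart}

Proposition~\ref{prop:consecutive} covers all odd degrees from $11$ onwards. The two smaller degrees are handled by the following lemma, whose proof comes after the deduction of the theorem. The inequality $e(7)<7$ is due to Stewart~\cite{St12}.

\begin{lem}\label{lem:small}
We have $e(7)\le5$ and $e(9)\le7$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:stewart} using Lemma~\ref{lem:small}]
We have $\sum_{m\le11}\varphi(m)=42$, and $\varphi(m)\ge4$ for all $m\ge12$. Hence
\[
\sum_{m\le d}\varphi(m)\ge4d-2\qquad\text{for }d\ge11.
\]
By Proposition~\ref{prop:consecutive}, every non-reciprocal $\alpha$ of degree $d\ge11$ has $E_0(\alpha)<d$. Together with Lemma~\ref{lem:small}, this proves the assertion for odd $d$.

For any $d\ge2$, Theorem~\ref{thm:general} gives
\[
e(d)\le u(d)\le\frac d2+C_2\sqrt d\,(\log d)^4,
\]
which is less than $d$ once $d$ exceeds an effectively computable constant.
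\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Suppose that $d$ is odd and $E_0(\alpha)\ge6$. If $\xi^4=1$ or $\xi^6=1$, then $f(\xi)$ is a unit of $\Z[i]$ or of $\Z[\zeta_3]$, so it has modulus $1$. By Lemma~\ref{lem:groupring}(a),
\[
f\equiv\varepsilon x^{a'}\pmod{x^4-1},\qquad f\equiv\varepsilon x^{a''}\pmod{x^6-1},
\]
where $\varepsilon=f(1)=\pm1$. Evaluation at $-1$ shows that $a'$ and $a''$ have the same parity. So there is an integer $a\ge0$ with $a\equiv a'\pmod4$ and $a\equiv a''\pmod6$, and then
\[
f\equiv\varepsilon x^a\pmod L,\qquad L(x)=(x^6-1)(x^2+1).
\]

Let
\[
f_1(x)=\tfrac12\bigl(f(x)-(-1)^af(-x)\bigr)
\]
be the sum of the terms of $f$ whose exponents have parity opposite to that of $a$. Since $L$ is an even polynomial, $L$ divides $f_1$. Moreover, $f_1\ne0$, because $f$ has odd degree and a non-zero constant term. It follows that $d\ge\deg L=8$, and so $e(7)\le5$.

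Now suppose that $d=9$ and $E_0(\alpha)\ge8$. Then $f_1=cx^jL$, where $c$ is a non-zero integer, $j\in\{0,1\}$, and $j-a$ is odd. By Lemma~\ref{lem:groupring}(b), there is an integer $b$ such that $g(\xi)=\xi^b$ whenever $\xi^8=1$. As $g(i)=i^{2a}$, we have $b\equiv2a\pmod4$.

Put $q(x)=x^{-a}f(x)$. For $\xi=\pm\zeta_8$,
\[
q(\xi)\big/\,\overline{q(\xi)}=\xi^{b-2a}=(-1)^{(b-2a)/4}.
\]
Thus $q(\zeta_8)$ and $q(-\zeta_8)$ are both real or both purely imaginary. On the other hand, $L(\zeta_8)=-2i$, and so
\[
\tfrac12\bigl(q(\zeta_8)-q(-\zeta_8)\bigr)=\zeta_8^{-a}f_1(\zeta_8)=-2ic\,\zeta_8^{\,j-a}.
\]
Since $j-a$ is odd, this number is neither real nor purely imaginary. This contradiction shows that $e(9)\le7$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:stewart} is unaffected if roots of unity are admitted in the definition of $e(d)$. Let $\alpha$ have order $N>1$, let $p$ be the largest prime factor of $N$, and let $q$ be the largest power of $p$ dividing $N$. Then $\alpha^{N/q}-1$ is not a unit, and $E_0(\alpha)<N/q\le N/p\le\varphi(N)=\deg\alpha$.
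\end{rem}

\end{document}
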